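\documentclass{amsart}

\usepackage{amsmath, amssymb}

\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Stab}{Stab}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\D{\mathcal{D}}
\def\I{\mathcal{I}}
\def\K{\mathcal{K}}
\def\U{\mathcal{U}}
\def\sli{\mathcal{P}}
\def\alp{\alpha}
\def\lam{\lambda}
\def\Xreg{X_{\mathrm{reg}}}
\def\CY{\mathrm{CY}}
\def\uw{\underline{w}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

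\title[Contractibility of the space of stability conditions]
{Connectedness and contractibility of the space of stability conditions for preprojective algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $Q$ be a connected quiver without loops which is not of ADE type. We prove that the whole space of stability conditions on the bounded derived category of nilpotent modules over the preprojective algebra of $Q$ is connected and contractible. This settles a conjecture of Ikeda. We also classify the spherical objects and the finite length hearts of this category.
\end{abstract}
\maketitle

\section{Introduction}

Bridgeland \cite{Br1} attached to a triangulated category $\D$ a complex manifold $\Stab(\D)$ whose points are the stability conditions on $\D$. For several $2$-Calabi-Yau ($\CY_2$) categories, one component of $\Stab(\D)$ is known to cover a domain defined by a root system \cite{T,Br2,Br3}. One expects that this component is simply connected and that there is no other. The second expectation is not a formality: for some Calabi-Yau threefolds there are infinitely many components \cite{No,OY}.

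For the derived category $\D_Q$ of the preprojective algebra of a quiver $Q$ without loops, Ikeda \cite{Ik} proved the covering property and stated both expectations as a conjecture. In this paper we prove his conjecture for every $Q$, and we show that $\Stab(\D_Q)$ is contractible.

\subsection{Summary of results}
Throughout, $Q$ is a finite connected quiver without loops, not of ADE type, with vertex set $Q_0=\{1,\dots,n\}$. Multiple arrows are allowed. Let $\A_Q$ be the category of finite dimensional nilpotent modules over the preprojective algebra $\Pi(Q)$ over $\C$, and let $S_1,\dots,S_n$ be its simple objects. The category $\D_Q:=D^b(\A_Q)$ is $\CY_2$, and its Grothendieck group with the Euler form is the root lattice $L$ of $Q$. As in \cite{Ik}, stability conditions are required to have the support property. The component of $\Stab(\D_Q)$ containing those with heart $\A_Q$ is denoted by $\Stab^{\circ}(\D_Q)$.

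Let $W$ be the Weyl group and $G_W=\langle\sigma_1,\dots,\sigma_n\rangle$ its Artin group. Sending $\sigma_i$ to the spherical twist $\Phi_i$ along $S_i$ defines a surjection $\rho\colon G_W\to\Br(\D_Q)\subset\Aut(\D_Q)$ \cite{ST}. We write $gY$ for $\rho(g)(Y)$. Let $\Xreg\subset\Hom_\Z(L,\C)$ be the set of $Z$ which vanish at no real root and at no non-zero point of the imaginary cone.

By \cite[Theorem 1.1]{Ik}, the group $\Br(\D_Q)$ preserves $\Stab^\circ(\D_Q)$, and the central charge induces a regular covering
\begin{equation}\label{cover}
\underline{\pi}\colon\Stab^{\circ}(\D_Q)\longrightarrow\Xreg/W .
\end{equation}
The fundamental group of the base is $\Z\times G_W$, and $(k,g)$ acts on the covering space by $[2k]\circ\rho(g)$. Our main result is the following.

\begin{thm}\label{main}
The space $\Stab(\D_Q)$ is connected and contractible, and $\rho\colon G_W\to\Br(\D_Q)$ is an isomorphism. Thus $\Stab(\D_Q)$ is the universal cover of $\Xreg/W$, with deck group $\Z[2]\times G_W$.
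\end{thm}

This contains both parts of \cite[Conjecture 1.3]{Ik}. For $Q$ of affine type, $\D_Q$ is the derived category of coherent sheaves supported on the exceptional fibre of the minimal resolution of a Kleinian singularity \cite{Br3}. So the theorem applies to these surfaces in all types A, D and E.

The proof of connectedness has two ingredients. For the first, call $Y\in\D_Q$ a \emph{semibrick} if $\Hom(Y,Y[k])=0$ for $k<0$ and $\End(Y)$ is semisimple. Two objects $X,Y$ are \emph{orthogonal} if $\Hom^\bullet(X,Y)=0$; this relation is symmetric by the $\CY_2$ property. An object is \emph{connected} if it is not the direct sum of two non-zero orthogonal objects.

\begin{thm}\label{semibrick}
For every connected semibrick $Y\in\D_Q$ there are $g\in G_W$ and $k\in\Z$ such that $gY[k]\in\A_Q$.
\end{thm}

The second ingredient says that for a stability condition in \emph{any} component, every root is proportional to a semistable class (Proposition \ref{existence}). We also obtain the following classification.

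\begin{cor}\label{classification}
\begin{itemize}
\item[(1)] Every spherical object of $\D_Q$ is isomorphic to $gS_i$ for some $g\in G_W$ and $i\in Q_0$.
\item[(2)] The group $\Z[1]\times G_W$ acts simply transitively on the set of bounded t-structures on $\D_Q$ with finite length heart.
\item[(3)] Every autoequivalence of $\D_Q$ can be written uniquely, up to isomorphism, as $[k]\circ\rho(g)\circ F$ with $F(\A_Q)=\A_Q$.
\end{itemize}
\end{cor}

\subsection{Earlier work}
For the analogous categories of ADE type, faithfulness of the braid group action is proved in \cite{ST,BT}, connectedness in \cite{IUU,BDL,HW}, and contractibility in \cite{QW}. The ADE case of Theorem \ref{semibrick} is due to Hara and Wemyss \cite{HW}. For affine type A, see \cite{Ok,IU,IUU}. We know of no earlier proof of connectedness, or of Corollary \ref{classification} (1) and (2), in affine types D and E or for general quivers of indefinite type. Heng and Licata \cite{HL} extended the covering theorem to all Coxeter graphs, and conjectured faithfulness and contractibility of the distinguished component.

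The closest work is the recent proof by OpenAI \cite{OA1} of the $K(\pi,1)$ conjecture for Artin groups, and our method owes much to it. The following ideas come from \cite{OA1}: the framing vertex, the use of harmonic extensions of multiplicity vectors as heights on spherical cosets, and the convex hull of the classes of submodules. Proposition \ref{key} is a version of the isolated-layer obstruction of \cite{OA1}. The difference is that it applies to any semibrick, which need not be known to lie in the braid orbit of a given object. This is what gives access to unknown components of $\Stab(\D_Q)$.

Section \ref{sec:action} follows the strategy of \cite{OA1}, with a different treatment of the lower links. The contractibility of the Deligne complex obtained there is a special case of the main theorem of \cite{OA1} and is not new. The companion paper \cite{OA2} determines the stabilizers of framing objects, and hence proves faithfulness, in a framed graded model in which a label $\infty$ is a double edge. We give a full proof because we need the category $\D_Q$ itself, with arbitrary numbers of arrows. No result of \cite{OA1,OA2} is assumed.

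Proposition \ref{existence} uses Langton's elementary modifications \cite{La}; see \cite{BLM} for their use with stability conditions in families.

\subsection{Further problems}
We do not treat quivers with loops, hearts of infinite length, or stability conditions without the support property. Our arguments depend on a heart with finitely many simple objects, so they do not address the corresponding conjecture for K3 surfaces \cite{Br2}.

\section{Root systems and Artin groups}

\subsection{Roots and the regular subset}
We write $L=\bigoplus_i\Z\alp_i$ with $\alp_i=[S_i]$, and $(\alp_i,\alp_j)=(A_Q)_{ij}$, where $A_Q$ is the generalized Cartan matrix. The simple reflections are $r_i$, and $\ell$ is the length function of $W$. For $z=\sum z_i\alp_i\in L_\R:=L\otimes\R$, put $|z|:=\sum z_i$. We write $z\ge z'$ for the coordinatewise order, and $z>z'$ if moreover $z\ne z'$.

The real roots are the elements of the orbits $W\alp_i$. The positive imaginary roots are the $W$-translates of those $\alp>0$ in $L$ which have connected support and satisfy $(\alp,\alp_i)\le0$ for all $i$. They exist because $Q$ is not of ADE type. The imaginary cone $I$ is the closed convex cone which they span.

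\begin{prop}[\cite{Ik}, Proposition 2.6 and Corollary 2.16]\label{roots}
\begin{itemize}
\item[(1)] The union of the rays through the positive imaginary roots is dense in $I$.
\item[(2)] For $Z\in\Xreg$ there are $w\in W$ and $c\in\C^*$ such that $\mathrm{Im}\,(c\cdot wZ)(\alp_i)>0$ for all $i$.
\end{itemize}
\end{prop}

\subsection{Harmonic projections}
For $T\subset Q_0$, let $L_T\subset L_\R$ be the real span of the $\alp_s$ with $s\in T$. Let $W_T\subset W$ and $G_T\subset G_W$ be the standard parabolic subgroups. We call $T$ \emph{spherical} if $W_T$ is finite; the empty set is included. In this case the submatrix $A_T$ of $A_Q$ is positive definite and $A_T^{-1}$ has non-negative entries, so we can define
\[
h_T\colon L_\R\longrightarrow L_\R
\]
to be the projection onto $L_T^\perp$ with kernel $L_T$. The vector $h_Tz$ has the same coordinates as $z$ outside $T$ and is determined by them. There is an integer $d>0$ with $h_T(L)\subset\frac1dL$ for all $T$. If $T'\subset T$ and $x=h_Tz$, then $h_Th_{T'}=h_T$ and
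\begin{equation}\label{face}
h_{T'}z=x+\sum_{s\in T\setminus T'}(z_s-x_s)\,h_{T'}\alp_s .
\end{equation}

\begin{lem}\label{harmonic}
Let $T$ be spherical and $z\in L_\R$.
\begin{itemize}
\item[(1)] If $z\ge0$, then $h_Tz\ge0$. In particular $h_T\alp_j>0$ for $j\notin T$.
\item[(2)] If $(z,\alp_s)\ge0$ for all $s\in T$, then $h_Tz\le z$, with equality only if all these numbers vanish. The same holds with both inequalities reversed.
\item[(3)] Let $z\ge0$, and let $J\subset Q_0$ be connected. If the numbers $(z,\alp_j)$, $j\in J$, are non-negative and not all zero, then $J$ is spherical.
\end{itemize}
\end{lem}
\begin{proof}
The vector $z-h_Tz\in L_T$ has coordinates $A_T^{-1}\bigl((z,\alp_s)\bigr)_{s\in T}$. This gives (2). For (1), apply (2) to the part of $z$ supported outside $T$.

In (3), let $u\ge0$ be the restriction of $z$ to $J$. The off-diagonal entries of $A_Q$ are non-positive, so $A_Ju\ge0$ and $A_Ju\neq0$. By \cite[Theorem 4.3]{Kac1}, this is impossible in affine or indefinite type.
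\end{proof}

\subsection{The Deligne complex}
Let $\K$ be the poset of pairs $(T,G_Tg)$ with $T$ spherical and $g\in G_W$, ordered by inclusion in both entries. Its realization $|\K|$ is connected, since the $\sigma_i$ generate $G_W$.

Up to homotopy, $\Xreg/W$ is the product of a circle and the orbit space of the hyperplane complement over the interior of the Tits cone \cite[Section 2.5]{Ik}. The theorem of Charney and Davis therefore reads as follows.

\begin{prop}[\cite{CD}, Section 1.5]\label{CD}
The universal cover of $\Xreg/W$ is homotopy equivalent to $|\K|$.
\end{prop}

Now fix a spherical $T$. We recall some standard facts \cite{BS,De,vdL}. The group $G_T$ is the Artin group of $W_T$. Let $G_T^+$ be its positive monoid, $\uw\in G_T^+$ the lift of a reduced word for $w\in W_T$, and $\Delta_T$ the lift of the longest element. The prefix order ($p\preceq q$ if $p^{-1}q\in G_T^+$) and the suffix order make $G_T$ a lattice, and each $G_{T'}$ with $T'\subset T$ is a sublattice.

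For $p\in G_T^+$ put $R(p):=\{s\in T\mid p\in G_T^+\sigma_s\}$. Every $q\in G_T^+$ has a unique \emph{normal decomposition}
\[
q=p\,\uw\quad\text{with $p\in G_T^+$ and $\ell(r_sw)<\ell(w)$ for all $s\in R(p)$.}
\]
Here $\uw$ is the greatest common suffix of $q$ and $\Delta_T$, and $R(q)=R(\uw)$. The factor $q^\flat:=p$ is the prefix join $1\vee q\Delta_T^{-1}$, so $q\mapsto q^\flat$ is monotone for $\preceq$.

Let $V_T$ be the dual space of $L_T$, and let $C_T:=\{\lam\in V_T\mid\lam(\alp_s)\ge0\text{ for }s\in T\}$. Every $\theta\in V_T$ equals $w\lam$ for some $w\in W_T$ and a unique $\lam\in C_T$. Put $T(\lam):=\{s\in T\mid\lam(\alp_s)=0\}$, and define a complex of simplicial cones by
\[
\U_T:=(G_T^+\times C_T)/\!\sim,\qquad (p,\lam)\sim(q,\lam)\iff pG_{T(\lam)}=qG_{T(\lam)} .
\]
For $p\in G_T^+$ we have a convex cone and a cellular map
\[
\Omega_p:=\{\theta\in V_T\mid\theta(\alp_s)\le0\text{ for }s\in R(p)\},\qquad
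\iota_p\colon\Omega_p\to\U_T,\quad w\lam\mapsto(p\uw,\lam).
\]
The next lemma is a form of the decomposition used by Deligne \cite{De}.

\begin{lem}\label{gluing}
The space $\U_T$ is obtained from $\Omega_1=V_T$ by attaching the cones $\Omega_p$ along their boundaries by the maps $\iota_p$, in order of increasing length of $p$.
\end{lem}
\begin{proof}
For $T'\subset T$, a non-empty set $qG_{T'}\cap G_T^+$ is closed under prefix meets, so it has a least element $q_0$. This is its only element with $R(q_0)\cap T'=\emptyset$. Hence every point of $\U_T$ has a unique representative $(q,\lam)$ with $R(q)\cap T(\lam)=\emptyset$.

If $\theta=w\lam$ with $w$ shortest, then $\ell(r_sw)<\ell(w)$ if and only if $\theta(\alp_s)<0$. By the normal decomposition, the above representatives thus correspond bijectively to the pairs $(p,\theta)$ with $\theta$ in the interior of $\Omega_p$.

Finally let $\theta=w\lam\in\partial\Omega_p$, with $w$ shortest. Then $\theta(\alp_s)=0$ for some $s\in R(p)$, so $p\uw=(p\sigma_s^{-1})\,\underline{r_sw}$, and $(p\uw)^\flat$ is shorter than $p$. The distinguished representative $(q_0,\lam)$ of $\iota_p(\theta)$ has $q_0\preceq p\uw$. Hence $q_0^\flat$ is also shorter than $p$.
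\end{proof}

\section{Derived categories of preprojective algebras}\label{sec:derived}
In this section and the next we write $\A=\A_Q$ and $\D=\D_Q$. The symbols $H^l$, $\D^{\le0}$ and $\D^{[a,b]}$ refer to the standard t-structure. For $T\subset Q_0$, let $\A_T$ and $\D_T$ be the Serre subcategory and the triangulated subcategory generated by the $S_s$ with $s\in T$.

\subsection{Cohomology of semibricks}
By the $\CY_2$ property, modules $M,N\in\A$ have no extensions in degrees above $2$, and
\begin{equation}\label{euler}
([M],[N])=\dim\Hom(M,N)-\dim\Ext^1(M,N)+\dim\Hom(N,M).
\end{equation}
For spherical objects the following argument appears in \cite{IU}.

\begin{lem}\label{ext}
If $Y$ is a semibrick and $l<k$, then $\Ext^1(H^kY,H^lY)=0$.
\end{lem}
\begin{proof}
Consider the spectral sequence
\[
E_2^{p,q}=\bigoplus_k\Ext^p(H^kY,H^{k+q}Y)\ \Longrightarrow\ \Hom(Y,Y[p+q]).
\]
Only the columns $p=0,1,2$ occur, so $E_2^{1,q}=E_\infty^{1,q}$. For $q\le-2$ this vanishes because $Y$ has no negative self-extensions. For $q=-1$ it is a quotient of the ideal of endomorphisms which are zero on cohomology. This ideal is nilpotent, so it is zero.
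\end{proof}

\subsection{Spherical twists}
The twist $\Phi_i$ fits into a triangle $\Hom^\bullet(S_i,Y)\otimes S_i\to Y\to\Phi_iY$. It acts on $L$ by $r_i$. We have $\Phi_iS_i\cong S_i[-1]$, and $\Phi_i^{\pm1}S_j\in\A$ for $j\ne i$. Therefore $\Phi_i\A\subset\D^{[0,1]}$ and $\Phi_i^{-1}\A\subset\D^{[-1,0]}$.

\begin{lem}\label{twist}
\begin{itemize}
\item[(1)] Let $T\subset Q_0$ and $g\in G_T$. Then $[H^l(gY)]-[H^lY]\in L_T$, and $H^l(gY)$ lies in the triangulated subcategory generated by $H^lY$ and $\D_T$. If $Y$ is orthogonal to $\D_T$, then $gY\cong Y$.
\item[(2)] Let $Y\in\D^{\le l}$. Then $\Phi_iY\in\D^{\le l}$ if and only if $\Hom(H^lY,S_i)=0$.
\item[(3)] Let $Y\in\D^{\ge l}$. Then $\Phi_i^{-1}Y\in\D^{\ge l}$ if and only if $\Hom(S_i,H^lY)=0$.
\end{itemize}
\end{lem}
\begin{proof}
The maps $H^lY\to H^l(\Phi_iY)$ have kernel and cokernel in $\A_{\{i\}}$, and (1) follows. In (2), take $l=0$. Then $H^1(\Phi_iY)\in\A_{\{i\}}$ is zero if and only if $\Hom(\Phi_iY,S_i[-1])=\Hom(Y,S_i)$ is zero. Statement (3) is dual.
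\end{proof}

\begin{lem}\label{brick}
Let $M\in\A$ satisfy $\End(M)=\C$, $M\not\cong S_i$ and $([M],\alp_i)>0$. Then one of $\Phi_i^{\pm1}M$ is a module, and its class is $r_i[M]<[M]$.
\end{lem}
\begin{proof}
If there were non-zero maps $M\to S_i\to M$, their composite would be invertible. So Lemma \ref{twist} (2) or (3) applies.
\end{proof}

Let $T$ be spherical and $M\in\A$. By a \emph{$T$-submodule} of $M$ we mean a submodule which lies in $\A_T$. Define a convex piecewise linear function on $V_T$ by
\[
f_M(\theta):=\max_N\ \theta\bigl([M/N]-h_T[M]\bigr),
\]
where $N$ runs through the $T$-submodules of $M$. The next lemma collects known properties of reflection functors (compare \cite{BKT}). The symbol $\uw^{-1}$ denotes the inverse of $\uw$.

\begin{lem}\label{reflection}
Let $T$ be spherical, $w\in W_T$ and $M\in\A$.
\begin{itemize}
\item[(1)] We have $\uw\A\subset\D^{[0,1]}$ and $\uw^{-1}\A\subset\D^{[-1,0]}$.
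\item[(2)] If $\Hom(S_s,M)=0$ for all $s\in T$, then $\uw^{-1}M\in\A$. If $\Hom(M,S_s)=0$ for all $s\in T$, then $\uw M\in\A$.
\item[(3)] If $M\in\A_T$, then $H^0(\Delta_T^{-1}M)=0$.
\item[(4)] If $Y\in\D^{\le0}$, $H^0Y=M$ and $\lam\in C_T$, then
\[
\lam\bigl([H^0(\uw^{-1}Y)]-h_T[M]\bigr)=f_M(w\lam).
\]
\end{itemize}
\end{lem}
\begin{proof}
The two inclusions in (1) are equivalent, and we prove the first by induction on length. Suppose that it holds for $w$, and let $\ell(wr_s)>\ell(w)$. The heart $\uw\A$ is a tilt of $\A$, so its simple object $\uw S_s$ lies in $\A$ or in $\A[-1]$. Since $w\alp_s>0$, it lies in $\A$. The heart $\uw\Phi_s\A$ is generated under extensions by $\uw S_s[-1]$ and objects of $\uw\A$. This proves (1).

Let $N_w\subset M$ be the torsion part of $M$ for this tilt. Thus $\uw^{-1}N_w\in\A[1]$ and $\uw^{-1}(M/N_w)\in\A$. By Lemma \ref{twist} (1), $N_w$ is a $T$-submodule. This gives the first half of (2), and the second half is dual. We also obtain
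\[
[H^0(\uw^{-1}M)]=w^{-1}[M/N_w].
\]
For $M\in\A_T$ and the longest element, the right side is $\le0$. This proves (3).

The functor $H^0\circ\uw^{-1}$ is right exact on $\A$. So for every $T$-submodule $N$,
\[
w^{-1}[M/N_w]\ \ge\ [H^0(\uw^{-1}(M/N))]\ \ge\ w^{-1}[M/N].
\]
Since $H^0(\uw^{-1}Y)=H^0(\uw^{-1}M)$ and $w$ fixes $h_T[M]$, this gives (4).
\end{proof}

\subsection{Twisted complexes}\label{sec:twisted}
Let $\Lambda:=\Hom^\bullet(S,S)$, where $S=\bigoplus_iS_i$. This graded algebra has a basis consisting of idempotents $e_i$ in degree $0$, elements $\xi_a,\xi_{a^*}$ in degree $1$ for the arrows $a$ of $Q$, and elements $\omega_i$ in degree $2$. For $a\colon i\to j$ we have $\xi_a\xi_{a^*}=\omega_i$ and $\xi_{a^*}\xi_a=-\omega_j$. All other products of basis elements of positive degree vanish. Up to isomorphism, $\Lambda$ and $\Pi(Q)$ do not depend on the orientation of $Q$.

A \emph{twisted complex} is a pair $(P,\delta)$. Here $P$ is a finite direct sum of shifts of the modules $e_i\Lambda$, and $\delta\in\End_\Lambda^1(P)$ is strictly triangular with $\delta^2=0$. Since $Q$ is not of ADE type, $\Pi(Q)$ is Koszul \cite{EE}. By Koszul duality \cite{Kel1,Kel2}, $\D_Q$ is equivalent to the homotopy category of twisted complexes, with $S_i$ corresponding to $e_i\Lambda$. In particular, if $Q$ is a full subquiver of $\widehat Q$, then $\D_Q$ is a full subcategory of $\D_{\widehat Q}$.

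\section{Classification of semibricks}

\subsection{Splitting off the top cohomology}
The following proposition is used for both connectedness and simple connectedness.

\begin{prop}\label{key}
Let $Y\in\D^{[-m,0]}$ be a semibrick, let $T$ be spherical, and put $x:=h_T[H^0Y]$. Call $g\in G_T$ admissible if $gY\in\D^{[-m,0]}$. Assume that
\begin{itemize}
\item[(a)] $(x,[H^lY])\le0$ for all $l<0$;
\item[(b)] $[H^0(gY)]_s>x_s$ for all admissible $g$ and all $s\in T$.
\end{itemize}
Then there is an admissible $g$ such that $H^0(gY)$ is orthogonal to $H^l(gY)$ for all $l<0$. In particular $gY\cong H^0(gY)\oplus\tau_{<0}(gY)$.
\end{prop}
\begin{proof}
By Lemma \ref{twist} (1), neither $x$ nor the hypotheses change when $Y$ is replaced by $gY$ with $g$ admissible. We show by induction on $l=-m,\dots,0$ that such replacements achieve the following condition.
\begin{itemize}
\item[$(*_l)$] For every $k<l$, the module $H^kY$ is orthogonal to $\D_T$ and to $H^0Y$.
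\end{itemize}
It is empty for $l=-m$. Assume $(*_l)$ with $l<0$, and let $Y':=\tau_{<l}Y$ and $Y'':=\tau_{\ge l}Y$. Then $gY'\cong Y'$ for all $g\in G_T$. So if $gY''\in\D^{[l,0]}$, then $g$ is admissible, $\tau_{\ge l}(gY)\cong gY''$, and $gY$ satisfies $(*_l)$ by Lemma \ref{twist} (1).

Condition $(*_l)$ implies
\begin{equation}\label{tophom}
\Hom(H^0Y,H^lY)=0 .
\end{equation}
Indeed, for a map $u\colon H^0Y\to H^lY$, the composite $H^0Y\to H^lY\to Y''[l]$ lifts to $Y[l]$, because $H^0Y$ is orthogonal to $Y'$. The resulting map $Y\to H^0Y\to Y[l]$ induces $u$ on $H^0$, and it vanishes since $l<0$.

\emph{Step 1.} We first remove the $T$-submodules of $H^lY$, as in \cite{HW}. Choose $w\in W_T$ of maximal length with $\uw Y''\in\D^{\le0}$. Then $\uw Y''\in\D^{[l,0]}$. Put $M:=H^0(\uw Y'')$ and $B:=H^l(\uw Y'')$. By \eqref{tophom}, applied to $\uw Y$, we have $\Hom(M,B)=0$.

Let $s\in T$. If $\ell(r_sw)<\ell(w)$, then $\Phi_s^{-1}\uw Y''=\underline{r_sw}\,Y''\in\D^{\ge l}$, so $\Hom(S_s,B)=0$ by Lemma \ref{twist} (3). Otherwise maximality and Lemma \ref{twist} (2) give a surjection $M\to S_s$, and again $\Hom(S_s,B)=0$. Replacing $Y$ by $\uw Y$, we have
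\[
M=H^0Y,\qquad B=H^lY,\qquad \Hom(M,B)=0,\qquad\Hom(\A_T,B)=0 .
\]

\emph{Step 2.} By Lemma \ref{reflection} (1) and (2), $\uw^{-1}Y''\in\D^{[l,0]}$ for every $w\in W_T$. Hence every $\uw^{-1}$ is admissible. By (b) and Lemma \ref{reflection} (4), $f_M(\theta)>0$ for all non-zero $\theta\in V_T$. This means that $0$ is an interior point of the polytope
\[
P:=\mathrm{conv}\{\,[M/N]-x\mid N\text{ is a $T$-submodule of }M\,\}\subset L_T .
\]

\emph{Step 3.} Let $N$ be a $T$-submodule of $M$. Then $\Hom(M/N,B)=0$. Since $\Hom(N,B)=0$, the group $\Ext^1(M/N,B)$ embeds in $\Ext^1(M,B)$, which is zero by Lemma \ref{ext}. So \eqref{euler} gives
\[
([M/N],[B])=\dim\Hom(B,M/N)\ge0 .
\]
The affine function $z\mapsto(x+z,[B])$ is therefore non-negative on $P$. By (a), it is non-positive at the interior point $0$, so it vanishes identically.

It follows that $B$ is orthogonal to every $M/N$. Hence it is orthogonal to $M$ and to every $T$-submodule $N$. As $P$ has non-empty interior, each $S_s$ with $s\in T$ is a quotient $N/N'$ of two $T$-submodules. Thus $B$ is orthogonal to $\D_T$, and $(*_{l+1})$ holds.
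\end{proof}

\subsection{Proof of Theorem \ref{semibrick}}
We may assume $Y\neq0$. After applying an element of $G_W$ and a shift, we have $Y\in\D^{[-m,0]}$ with $m\ge0$ as small as possible. Suppose that $m>0$.

Consider all pairs $(g,T)$ with $g\in G_W$, $gY\in\D^{[-m,0]}$ and $T$ spherical. The numbers $|h_T[H^0(gY)]|$ lie in $\frac1d\Z_{\ge0}$. Choose a pair which minimizes this number and, subject to this, the cardinality of $T$. Replace $Y$ by $gY$ and put $x:=h_T[H^0Y]$.

If $(x,\alp_j)>0$ for some $j$, then $T\cup\{j\}$ is spherical by Lemma \ref{harmonic} (3), and $h_{T\cup\{j\}}x<x$ by Lemma \ref{harmonic} (2). This contradicts our choice. So $(x,\alp_j)\le0$ for all $j$, and condition (a) of Proposition \ref{key} holds.

If $g\in G_T$ is admissible and $[H^0(gY)]_s\le x_s$ for some $s\in T$, then \eqref{face} gives $h_{T\setminus\{s\}}[H^0(gY)]\le x$. This also contradicts our choice, so (b) holds.

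By Proposition \ref{key}, some $gY\in\D^{[-m,0]}$ is the orthogonal direct sum of $H^0(gY)$ and $\tau_{<0}(gY)$. Both summands are non-zero by the minimality of $m$. This contradicts the connectedness of $Y$. \qed

\begin{rem}
Connectedness cannot be omitted. For the Kronecker quiver, take non-isomorphic indecomposable representations $M,M'$ of class $\alp_1+\alp_2$. They are orthogonal, so $M\oplus M'[1]$ is a semibrick. Its class is zero, so it lies in no heart of the form $g\A[k]$.
\end{rem}

\subsection{Bricks and finite length hearts}

\begin{cor}\label{brickroot}
If $Y$ is a semibrick with $\End(Y)=\C$, then $[Y]$ is a root. If $Y$ is spherical, then $Y\cong gS_i$ for some $g\in G_W$ and $i\in Q_0$.
\end{cor}
\begin{proof}
By Theorem \ref{semibrick} and Lemma \ref{brick}, we have $Y\cong gM[k]$ for a module $M$ which is either simple or satisfies $([M],\alp_i)\le0$ for all $i$. In the second case $[M]$ is an imaginary root, because $M$ is indecomposable and so has connected support. This case is excluded for spherical $Y$, since then $([M],[M])=2$. Finally $S_i[k]\cong\Phi_i^{-k}S_i$.
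\end{proof}

\begin{cor}\label{hearts}
If the heart $\B$ of a bounded t-structure on $\D$ has finite length, then $g\B[k]=\A$ for some $g\in G_W$ and $k\in\Z$.
\end{cor}
\begin{proof}
The classes of the simple objects of $\B$ form a basis of $L$, so there are $n$ of them. Their direct sum $Y$ is a semibrick which generates $\D$. An orthogonal decomposition of $Y$ would induce one of $\D$. Each $S_i$ would lie in one factor, and $S_i,S_j$ would lie in the same factor for adjacent $i,j$. As $Q$ is connected, so is $Y$. Theorem \ref{semibrick} now gives $g\B[k]\subset\A$, and nested hearts of bounded t-structures coincide.
\end{proof}

\section{The action of the Artin group}\label{sec:action}
Let $\widehat Q$ be obtained from $Q$ by adding a vertex $o$ and one arrow from $o$ to each vertex of $Q$. In this section $\D:=\D_{\widehat Q}$, and we apply the preceding results to $\widehat Q$. The symbols $G_W$ and $\K$ still refer to $Q$, and spherical sets are subsets of $Q_0$. Put $E:=S_o$. Every $gE$ with $g\in G_W$ is spherical. By Lemma \ref{twist} (1), the $o$-coordinate of $[H^l(gE)]$ is $1$ for $l=0$ and is $0$ otherwise.

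\begin{thm}\label{deligne}
The complex $|\K|$ is contractible, and $gE\cong E$ only for $g=1$.
\end{thm}

\subsection{Heights}
For $v=(T,G_Tg)\in\K$, the vectors $h_T[H^l(gE)]$ depend only on $v$. Let $b(v)\ge0$ be the largest $l$ for which this vector is non-zero, and let $x(v)$ be the corresponding vector. Define
\[
\hgt(v):=\bigl(b(v),\,|x(v)|,\,-\#T\bigr).
\]
These triples are well-ordered lexicographically, and distinct comparable elements of $\K$ have different heights. The \emph{descending link} of $v$ is the join of the realizations of
\[
\K_+:=\{u>v\mid\hgt(u)<\hgt(v)\}\quad\text{and}\quad\K_-:=\{u<v\mid\hgt(u)<\hgt(v)\}.
\]
Fix $v=(T,G_Tg_0)$, write $b=b(v)$ and $x=x(v)$, and put
\[
J_+:=\{j\in Q_0\mid(x,\alp_j)>0\},\qquad J:=\{j\in Q_0\mid(x,\alp_j)\ge0\}\supset T .
\]

\begin{lem}\label{upper}
If $J_+\ne\emptyset$, then $\K_+$ is contractible.
\end{lem}
\begin{proof}
The poset $\K_+$ is the set of spherical $T'\supsetneq T$ with $|h_{T'}x|\le|x|$. By Lemma \ref{harmonic} (2), it contains every spherical $T'$ with $T\subsetneq T'\subset J$, and it contains no $T'$ with $T'\cap J=T$.

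For spherical $T'$, the set $(T'\cap J)\cup J_+$ is spherical. Indeed, each of its connected components either lies in $T'$, or meets $J_+$ and is spherical by Lemma \ref{harmonic} (3). So the inclusions
\[
T'\ \supset\ T'\cap J\ \subset\ (T'\cap J)\cup J_+\ \supset\ T\cup J_+
\]
compare order-preserving self-maps of $\K_+$. They give a homotopy from the identity to a constant map.
\end{proof}

\subsection{Lower links}
The elements $u=(T',G_{T'}g)<v$ are the simplices of a complex $\Sigma$, with the order reversed. The vertices of $u$ are the $(T\setminus\{s\},G_{T\setminus\{s\}}g)$ with $s\in T\setminus T'$, and the maximal simplices correspond to the elements of $G_Tg_0$. Call such a vertex \emph{low} if
\[
[H^l(gE)]_s=0\ \text{ for all }l>b,\qquad\text{and}\qquad[H^b(gE)]_s<x_s .
\]
Let $\Sigma^-$ be the subcomplex of simplices all of whose vertices are low.

We have $u\in\K_-$ if and only if $b(u)=b$ and $|x(u)|<|x|$. By \eqref{face}, every simplex of $\Sigma^-$ lies in $\K_-$, and every $u\in\K_-$ has a low vertex. Passing from $u$ to the face spanned by its low vertices therefore gives a homotopy equivalence $|\K_-|\simeq\Sigma^-$.

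Put $\I:=\{g\in G_Tg_0\mid gE\in\D^{\le b}\}$. If $u=(T',G_{T'}g)\le v$ has $b(u)=b$, then $H^l(gE)\in\A_{T'}$ for $l>b$. By Lemma \ref{reflection} (3), $\Delta_{T'}^{-k}g\in\I$ for large $k$. Hence $\I\ne\emptyset$, and every simplex of $\Sigma^-$ is a face of an element of $\I$.

\begin{lem}\label{lower}
The complex $\Sigma^-$ is empty or contractible.
\end{lem}
\begin{proof}
\emph{Step 1.} Order $G_Tg_0$ by setting $k\le g$ if $g\in G_T^+k$. This is a lattice, and $\I$ is a lower set because $\Phi_s^{-1}$ preserves $\D^{\le b}$. We claim that $\I$ is closed under joins.

Let $k\le g,g'$ with $g,g'\in\I$, and use induction on the length of $(g\vee g')k^{-1}$. We may assume $k\ne g,g'$. Choose $s,t\in T$ with $\sigma_sk\le g$ and $\sigma_tk\le g'$. By Lemma \ref{twist} (2), $H^b(kE)$ has no non-zero map to $S_s$ or to $S_t$. By Lemma \ref{reflection} (1) and (2), the element $k':=\sigma_sk\vee\sigma_tk=\Delta_{\{s,t\}}k$ lies in $\I$. The induction hypothesis with lower bound $\sigma_sk$ gives $g\vee k'\in\I$. With lower bound $\sigma_tk$, it then gives $g\vee g'=(g\vee k')\vee g'\in\I$.

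For $k\in\I$, let $\Sigma_k\subset\Sigma$ be the union of the maximal simplices $p^{-1}k$ with $p\in G_T^+$. Then $\Sigma^-$ is the directed union of the complexes $\Sigma^-\cap\Sigma_k$. It suffices to show that each of them is empty or contractible.

\emph{Step 2.} The cone over $\Sigma_k$ is $\U_T$. The formula
\[
F(p,\lam):=\lam\bigl([H^b(p^{-1}kE)]-x\bigr)
\]
defines a function on $\U_T$ which is linear on each simplicial cone. A vertex of $\Sigma_k$ is low exactly when $F$ is negative on its ray. Hence $\Sigma^-\cap\Sigma_k\simeq\{F<0\}$.

By Lemma \ref{reflection} (4), we have $F\circ\iota_p=f_M$ with $M=H^b(p^{-1}kE)$. In particular $\Omega_1\cap\{f_M<0\}$, for $p=1$, is convex. By Lemma \ref{gluing}, it remains to show for $p\ne1$ that $\Omega_p\cap\{f_M<0\}$ strongly deformation retracts onto $\partial\Omega_p\cap\{f_M<0\}$.

\emph{Step 3.} For $s\in R(p)$ we have $\sigma_sp^{-1}k\in\I$, so $\Hom(M,S_s)=0$. Let $\theta$ be an interior point of $\Omega_p$, and let $N$ attain the maximum in the definition of $f_M(\theta)$. Then $\Hom(S_s,M/N)=0$ for $s\in R(p)$, since otherwise enlarging $N$ would increase the value by $-\theta(\alp_s)>0$. By \eqref{euler},
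\[
(\alp_s,[M/N]-x)=(\alp_s,[M/N])\le0\qquad(s\in R(p)).
\]
Let $\beta\in L_{R(p)}$ satisfy $(\beta,\alp_s)=1$ for all $s\in R(p)$. Then $\beta\ge0$. Put $\eta:=(\beta,\cdot\,)\in V_T$. The last display shows that the one-sided derivative of $f_M$ in the direction $\eta$ is non-positive throughout the interior of $\Omega_p$. Thus
\[
\theta\longmapsto\theta+t\,\min_{s\in R(p)}\bigl(-\theta(\alp_s)\bigr)\,\eta\qquad(0\le t\le1)
\]
is the required retraction.
\end{proof}

\begin{lem}\label{source}
If $J_+=\emptyset$ and $\Sigma^-=\emptyset$, then $T=\emptyset$ and $g_0E\cong E$.
\end{lem}
\begin{proof}
There are no low vertices, so $[H^b(gE)]\ge x$ for all $g\in\I$. Choose $g\in\I$ for which the set
\[
T':=\{s\in T\mid[H^b(gE)]_s>x_s\}
\]
is as small as possible. By \eqref{face}, $h_{T'}[H^b(gE)]=x$. By minimality, every element of $G_{T'}g\cap\I$ gives the same set $T'$. So $Y=gE[b]$ and $T'$ satisfy condition (b) of Proposition \ref{key}, for any $m$ with $Y\in\D^{[-m,0]}$.

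They also satisfy (a). Indeed, $(x,\alp_j)\le0$ for $j\in Q_0$. If $b>0$, then $x_o=0$ and so $(x,\alp_o)\le0$. If $b=0$, then the modules $H^lY$ with $l<0$ have $o$-coordinate zero.

Since $gE$ is indecomposable, Proposition \ref{key} allows us to change $g$ within $G_{T'}g$ so that $gE$ is concentrated in degree $b$. Then $b=0$. By Lemma \ref{brick}, we may further assume that the module $M=gE$ satisfies $([M],\alp_s)\le0$ for all $s\in T'$. Lemma \ref{harmonic} (2) gives $[M]\le x$. Hence $T'=\emptyset$ and $[M]=x$.

Write $x=\alp_o+z$, where $z\ge0$ is supported on $Q_0$. Then
\[
2=(x,x)\le(x,\alp_o)=2-|z| .
\]
So $z=0$ and $M\cong E$. Finally $x=\alp_o$ is orthogonal to no $\alp_s$ with $s\in Q_0$, so $T=\emptyset$ and $g=g_0$.
\end{proof}

\subsection{Faithfulness}

\begin{proof}[Proof of Theorem \ref{deligne}]
By Lemmas \ref{upper}, \ref{lower} and \ref{source}, the descending link of $v$ is contractible unless $v=(\emptyset,\{g\})$ with $gE\cong E$. In that case it is empty, because $h_{T'}\alp_o>\alp_o$ for $T'\ne\emptyset$.

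Build $|\K|$ by adding the elements of $\K$ in order of height. Each step attaches the cone over a descending link. By transfinite induction, $|\K|$ is homotopy equivalent to the discrete set $\{g\in G_W\mid gE\cong E\}$. Since $|\K|$ is connected, this set has one element.
\end{proof}

\begin{prop}\label{free}
If $g\in G_W$ and $g\A_Q=\A_Q[k]$, then $g=1$ and $k=0$.
\end{prop}
\begin{proof}
Inverting $g$ if necessary, we assume $k\ge0$. Let $w\in W$ be the image of $g$. Then $(-1)^kw$ permutes the simple roots of $Q$. As $W$ preserves the positive imaginary roots, $k$ is even, and hence $w=1$. So $gS_i\cong S_i[k]$ for all $i\in Q_0$.

It follows that $\Hom(gE,S_i[l])$ vanishes for $l\ne1+k$, and that $\Hom(S_i,gE[l])$ vanishes for $l\ne1-k$. The modules $H^l(gE)$ with $l\ne0$ lie in $\A_Q$, so the first statement gives $gE\in\D^{\le0}$.

Suppose that the lowest non-zero cohomology $B=H^l(gE)$ has $l<0$. The second statement gives $l=1-k$, and then
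\[
\Ext^1(S_i,B)\subset\Hom(S_i,gE[l+1])=0\qquad(i\in Q_0).
\]
Thus $B$ is injective in $\A_Q$, which contradicts $\Ext^2(B,B)\cong\End(B)^*\ne0$.

So $gE$ is a module of class $w\alp_o=\alp_o$, that is, $gE\cong E$. Theorem \ref{deligne} gives $g=1$, and therefore $k=0$.
\end{proof}

\section{Semistable objects in root classes}
In this section we show that the central charge of every stability condition on $\D_Q$ lies in $\Xreg$. For the distinguished component, \cite{Ik} proves this by wall-crossing from $\A_Q$. That is not available for an unknown component, and we deform the category instead.

\subsection{Liftable objects}
We use the twisted complexes of Section \ref{sec:twisted}. Fix $\lam\in\Hom_\Z(L,\C)$, and consider the central element $\omega_\lam:=\sum_i\lam(\alp_i)\omega_i\in\Lambda$. The functional $\omega_i\mapsto1$ on $\Lambda$ is graded symmetric. Combined with the supertrace, it gives a map $\tr\colon\End^2_\Lambda(P)\to\C$ which vanishes on graded commutators and satisfies $\tr(\omega_\lam)=\lam([P])$.

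\begin{defi}
A \emph{lift} of a twisted complex $(P,\delta)$ is an element $\delta_t\in\End^1_\Lambda(P)[[t]]$ with $\delta_0=\delta$ and $\delta_t^2=t\omega_\lam$. An object of $\D_Q$ is \emph{liftable} if some twisted complex representing it has a lift.
\end{defi}

\begin{lem}\label{start}
If $\alp$ is a positive root and $\lam(\alp)=0$, then there is a liftable object of class $\alp$.
\end{lem}
\begin{proof}
We may assume that $Q$ has no oriented cycles. By Kac's theorem \cite{Kac2}, $Q$ has an indecomposable representation $(X,x_a)$ of dimension vector $\alp$. By \cite[Theorem 3.3]{CB}, an indecomposable representation whose dimension vector is killed by $\lam$ extends to the deformed preprojective algebra. That is, there are maps $x_{a^*}$ such that $\sum_a[x_a,x_{a^*}]$ acts on $X_i$ as the scalar $\lam(\alp_i)$.

On the projective $\Lambda$-module with multiplicity spaces $X_i$, put
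\[
\delta_t:=\sum_a\,(x_a\otimes\xi_a+t\,x_{a^*}\otimes\xi_{a^*}).
\]
Then $\delta_t^2=t\omega_\lam$, and $\delta_0$ is strictly triangular because $Q$ has no oriented cycles.
\end{proof}

\begin{lem}\label{swap}
Let $A\to E\to C$ be an exact triangle with $E$ liftable and $\lam([A])\ne0$. Then there is a non-split exact triangle $C\to E'\to A$ with $E'$ liftable.
\end{lem}
\begin{proof}
Represent $A\to E$ by a closed morphism of twisted complexes whose target has a lift. The cone of the identity of $A$ has the lift
\[
\begin{pmatrix}\delta_A&1\\t\omega_\lam&-\delta_A\end{pmatrix}.
\]
The mapping cylinder of $A\to E$ is isomorphic, as a differential graded module, to the direct sum of $E$ and this cone. So it has a lift as well. Its underlying module is $A\oplus C$, with $A$ a subcomplex. Write the lift as $\delta_t$ and define $\delta_t'$ by
\[
\delta_t=\begin{pmatrix}a_t&b_t\\t\,c_t&d_t\end{pmatrix},\qquad
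\delta_t':=\begin{pmatrix}a_t&t\,b_t\\c_t&d_t\end{pmatrix},
\]
where $a_0=\delta_A$ and $d_0=\delta_C$. These matrices are conjugate after inverting $t$, so $(\delta'_t)^2=t\omega_\lam$. Thus $\delta'_0$ defines a liftable object $E'$ in a triangle $C\to E'\to A$ with connecting morphism $c_0$.

Write $a_t=a_0+t\dot a+\cdots$. The equation $\delta_t^2=t\omega_\lam$ gives
\[
a_0b_0+b_0d_0=0,\qquad a_0\dot a+\dot aa_0+b_0c_0=\omega_\lam .
\]
By the second equation, $\tr(b_0c_0)=\lam([A])\ne0$. If the triangle were split, then $c_0=d_0u-ua_0$ for some $u$ of degree $0$. The first equation would give $b_0c_0=-a_0(b_0u)-(b_0u)a_0$, which has trace zero.
\end{proof}

\subsection{Semistable reduction}
Let $\sigma=(Z,\sli)\in\Stab(\D_Q)$. The support property says that there is a constant $c>0$ such that
\begin{equation}\label{support}
|Z(\beta)|\ge c\,\|\beta\|
\end{equation}
for the class $\beta$ of every semistable object. For $E\ne0$, let $\phi^+(E)$ and $\phi^-(E)$ be the largest and smallest phases of its Harder-Narasimhan (HN) factors. The mass $m(E)$ is the sum of the absolute values of their central charges. For every exact triangle $C\to E\to A$ we have $m(E)\le m(C)+m(A)$ \cite[Proposition 3.3]{Ik2}.

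\begin{prop}\label{existence}
For every $\sigma\in\Stab(\D_Q)$ and every root $\alp$, there is a $\sigma$-semistable object whose class is a non-zero rational multiple of $\alp$.
\end{prop}
\begin{proof}
We may assume $\alp>0$. Choose $\lam$ with kernel $L\cap\Q\alp$, and let $E_0$ be given by Lemma \ref{start}. Let $\mathcal E$ be the collection of liftable objects $E$ of class $\alp$ such that
\[
m(E)\le m(E_0),\qquad\phi^-(E_0)\le\phi^-(E),\qquad\phi^+(E)\le\phi^+(E_0).
\]
Denote by $A_E$ the HN factor of $E$ of largest phase. By \eqref{support}, the pair $(\phi^+(E),|Z(A_E)|)$ takes finitely many values on $\mathcal E$. Choose $E$ for which it is lexicographically least. Put $A:=A_E$ and $\phi:=\phi^+(E)$, and complete $A\to E$ to a triangle $A\to E\to C$. It suffices to prove that $\lam([A])=0$.

Otherwise Lemma \ref{swap} gives a non-split triangle $C\to E'\to A$ with $E'$ liftable. We have $m(E')\le m(A)+m(C)=m(E)$, and the phases of $E'$ lie in $[\phi^-(E),\phi]$. So $E'\in\mathcal E$, and $\phi^+(E')=\phi$ by minimality.

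For $X\in\sli(\phi)$ we have $\Hom(X,C)=0$. Hence $\Hom(X,A_{E'})=\Hom(X,E')$ embeds in $\Hom(X,A)$, and $A_{E'}\to A$ is a monomorphism in the abelian category $\sli(\phi)$. It is not an isomorphism, because the triangle does not split. So $|Z(A_{E'})|<|Z(A)|$, a contradiction.
\end{proof}

\begin{cor}\label{regular}
The central charge of every $\sigma\in\Stab(\D_Q)$ lies in $\Xreg$.
\end{cor}
\begin{proof}
By Proposition \ref{existence}, the inequality \eqref{support} holds for all roots. By Proposition \ref{roots} (1), it holds on $I$.
\end{proof}

\section{Proof of main theorem}

\subsection{Connectedness}
Let $\sigma=(Z,\sli)\in\Stab(\D_Q)$. The actions of $\C$ and $G_W$ preserve $\Stab^\circ(\D_Q)$, so we may replace $\sigma$ by any point of its orbit. By Corollary \ref{regular} and Proposition \ref{roots} (2), we can assume
\[
\mathrm{Im}\,Z(\alp_i)>0\qquad(i=1,\dots,n).
\]
Let $\B=\sli((0,1])$ be the heart of $\sigma$. A stable object $X\in\B$ is a semibrick with $\End(X)=\C$, so $[X]$ is a root by Corollary \ref{brickroot}. This root is positive, since $\mathrm{Im}\,Z(X)\ge0$.

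By the support property, every object of $\B$ is a finite iterated extension of stable objects of $\B$. So the additive function $X\mapsto|[X]|$ takes positive integer values on the non-zero objects of $\B$, and $\B$ has finite length.

By Corollary \ref{hearts}, some $g\sigma[k]$ has heart $\A_Q$ and therefore lies in $\Stab^\circ(\D_Q)$. Hence $\sigma\in\Stab^\circ(\D_Q)$, and $\Stab(\D_Q)$ is connected.

\subsection{Contractibility}
By Proposition \ref{free}, the map $\rho$ is injective. The same proposition shows that no non-trivial element of $\pi_1(\Xreg/W)=\Z\times G_W$ fixes a stability condition with heart $\A_Q$. So the covering \eqref{cover} is universal. By Proposition \ref{CD} and Theorem \ref{deligne}, its total space is contractible. This completes the proof of Theorem \ref{main}. \qed

\subsection{Proof of Corollary \ref{classification}}
Part (1) is contained in Corollary \ref{brickroot}. Part (2) follows from Corollary \ref{hearts} and Proposition \ref{free}. For (3), apply (2) to the image of $\A_Q$ under the given autoequivalence. \qed

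\end{document}
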